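\documentclass[11pt,reqno]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thmintro}{Theorem}
\newtheorem{corintro}{Corollary}
\newtheorem{question}{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defintro}{Definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\HArea}{\operatorname{HArea}}
\newcommand{\FA}{\operatorname{FA}}
\newcommand{\FV}{\operatorname{FV}}
\newcommand{\calG}{\mathcal G}

\begin{document}

\title{Dehn functions of finitely presented groups need not be superadditive}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a finitely presented group whose Dehn function is polynomially bounded and is not equivalent to any superadditive function, disproving a conjecture of Guba and Sapir. We also show that the Dehn function of a torsion-free group with solvable word problem can be constant, up to a factor of three, on intervals of any prescribed computable length. It follows that taking the free product with $\Z$ can increase a Dehn function by an almost linear factor.
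\end{abstract}

\maketitle

\section{Introduction}

In his work on the Dehn functions of products of groups, Brick \cite{Brick} was led to a regularity condition that is now called \emph{superadditivity}: a function $f\colon\N\to\N$ is superadditive if $f(m+n)\ge f(m)+f(n)$ for all $m,n\geq1$. The least superadditive function above $f$ is its \emph{superadditive closure}
\[
\overline f(n)=\max\{f(n_1)+\dots+f(n_r): n_i\ge1,\ n_1+\dots+n_r=n\}.
\]
Guba and Sapir \cite{GS} proved that the Dehn function of a free product of two nontrivial finitely presented groups is equivalent to the superadditive closure of the maximum of their Dehn functions. In particular,
\begin{equation}\label{eq:GS}
\delta_{G*\Z}\asymp\overline{\delta_G}.
\end{equation}

Recall that $\delta_G(n)$ is the largest area of a null-homotopic word of length at most $n$; see Section~\ref{sec:dehn}. Superadditivity of $\delta_G$ thus expresses the expectation that several difficult words can be combined into one word that is as difficult as all of them together.

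\begin{question}\label{q:main}
Is the Dehn function of every finitely presented group equivalent to a superadditive function?
\end{question}

Guba and Sapir \cite{GS} conjectured that the answer is positive. The question enters the description of the set of all Dehn functions, since the realisation theorem of Sapir, Birget, and Rips \cite{SBR} has superadditivity as a hypothesis, as does the recent one of Gillis and Wagner \cite{GW}. It also enters combination theorems, such as Osin's bound for relatively hyperbolic groups \cite{Osin}, which is stated in terms of a superadditive closure. Dehn functions are known to have non-integer exponents \cite{BB,SBR} and even to oscillate \cite{Olsh}. However, we know of no earlier example that fails to be superadditive up to equivalence, even among groups with unsolvable word problem.

Here we answer Question~\ref{q:main} in the negative, both for groups with polynomially bounded Dehn function and for torsion-free groups.

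\subsection{Main result}

When its argument is multiplied by $r$, a superadditive function grows by a factor of at least $r$. Our Dehn functions hardly grow at all over very long intervals.

\begin{defintro}[Plateaus]
Let $\Phi\colon\N\to\N$. A non-decreasing function $f$ \emph{has $\Phi$-plateaus} if there are infinitely many $m\in\N$ such that
\[
f(m)\ge\Phi(m)\qquad\text{and}\qquad f(\Phi(m))\le 3f(m).
\]
\end{defintro}

The first inequality ensures that the plateaus are not hidden by the linear error term in the equivalence of functions. We write $\FA$ for the homological Dehn function, which is defined by filling loops with integral $2$-chains instead of discs.

\begin{thmintro}\label{thm:main}\leavevmode
\begin{enumerate}
\item\label{main:poly} Let $p\geq 1$ be an integer and $\Phi(m)=m^p$. There is a finite presentation whose Dehn function is bounded above by a polynomial and has $\Phi$-plateaus.
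\item\label{main:tf} Let $\Phi$ be any computable function. There is a finite presentation of a torsion-free group with solvable word problem whose Dehn function has $\Phi$-plateaus.
\end{enumerate}
In both cases, the function $\FA$ of the presentation also has $\Phi$-plateaus.
\end{thmintro}

Taking $\Phi(m)=m^3$ disproves the conjecture.

\begin{corintro}\label{cor:conj}
There is a finitely presented group $G$ such that neither $\delta_G$ nor $\FA_G$ is equivalent to a superadditive function. It can be chosen to have polynomially bounded Dehn function, or to be torsion-free with solvable word problem.
\end{corintro}

\subsection{Applications of the main result}

By \eqref{eq:GS}, these groups satisfy $\delta_{G*\Z}\not\asymp\delta_G$. As $G*\Z$ is hyperbolic relative to $G$, the superadditive closure cannot be removed from Osin's bound. The inequality $\overline f(n)\le nf(n)$, valid for non-decreasing $f$, shows that $\delta_{G*\Z}(n)\preccurlyeq n\,\delta_G(n)$ for every $G$. This estimate turns out to be essentially optimal.

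\begin{corintro}\label{cor:free}
Let $\omega\colon\N\to\N\setminus\{0\}$ be computable, non-decreasing, and unbounded. There is a torsion-free finitely presented group $G$ with solvable word problem such that
\[
\delta_{G*\Z}(n)\not\preccurlyeq \frac{n}{\omega(n)}\,\delta_G(n).
\]
For every $\varepsilon>0$, there is a finitely presented group $G$ with polynomially bounded Dehn function such that $\delta_{G*\Z}(n)\not\preccurlyeq n^{1-\varepsilon}\delta_G(n)$.
\end{corintro}

There are two common ways to measure homological fillings in dimension two: the function $\FA$ uses loops, whereas the function $\FV$ uses arbitrary $1$-cycles; see \cite{ABDY}. The choice matters.

\begin{corintro}\label{cor:cycles}
There is a finitely presented group $G$ with polynomially bounded Dehn function such that $\FA_G\not\asymp\FV_G$.
\end{corintro}

We do not compute the Dehn functions of our groups exactly, and we make no attempt to optimise the degree in Theorem~\ref{thm:main}\,\eqref{main:poly}. The groups in that part have torsion, and all our groups contain an abelian normal subgroup of infinite rank. This leaves the following open.

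\begin{question}
Is the Dehn function of a group with a finite classifying space always equivalent to a superadditive function?
\end{question}

\subsection{Strategy of the proof}

Suppose that a short word $z$ is expensive to fill, but that it is cheap to prove that $z$ is central and that $z^2=1$. Any number of conjugates of $z$ can then be collected and cancelled in pairs, so the expensive filling is needed at most once. If such words are rare, and are the only source of large area, then the Dehn function has plateaus. In the torsion-free case we replace $\Z/2$ by $\Z^2$ with its action of $\mathrm{SL}_2(\Z)$, and use that every vector is a sum of two primitive ones.

The obstacle is finite presentability. Infinitely many commutation relations can be enforced by adding generators, but the new generators must commute with $z$ as well.

We get around this by adapting the colouring method that Chang, Garc\'ia-Mej\'ia, and Migliorini \cite{CGMM} developed for Bestvina--Brady groups. They colour each piece of a word by a generator that commutes with it, attach this generator to every letter as a counterweight, and pay for a change of colour with a bigon. Their upper bounds come from cutting along corridors until only monochromatic words, bigons, and commutators remain. Their lower bounds come from a height that changes across annuli. We follow this scheme, although we use none of their theorems.

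In our setting, each central word can be written in three colours, and different colours commute. The bigons between two of the colours are filled by means of a stable letter that attaches counterweights, and this letter commutes with the third colour. Thus, no further generators are needed to move a central word past a stable letter: it is enough to recolour the word. For the lower bound, a central coefficient plays the role of the height, and it can change only across a long annulus.

The remaining ingredients are classical. The central words come from a variant of P.~Hall's matrix group \cite{Hall}, and the stable letters are those of Higman's rope trick \cite{Higman}. We also use Mihailova's fibre product \cite{Mih} and the embedding theorem of Birget, Ol'shanskii, Rips, and Sapir \cite{BORS}. The closest earlier constructions that we know are Abels' finitely presented group with infinitely generated centre \cite{Abels} and Ould Houcine's centre-preserving Higman embedding \cite{OH}.

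\subsection{Structure of the paper}

Section~\ref{sec:prelim} fixes notation, deduces the corollaries from Theorem~\ref{thm:main}, and prepares an embedding lemma. In Section~\ref{sec:construction}, we construct the groups and reduce Theorem~\ref{thm:main} to the estimates of Theorem~\ref{thm:estimates}. The upper estimates are proved in Section~\ref{sec:upper}, and the lower estimate in Section~\ref{sec:lower}.

\section{Preliminaries}\label{sec:prelim}

We write $F(S)$ for the free group on $S$ and $|w|$ for the length of a word $w$, and we set $[x,y]=xyx^{-1}y^{-1}$. For HNN extensions and Britton's Lemma, see \cite[Chapter IV]{LS}. A \emph{pinch} is a subword $s^{\mp1}us^{\pm1}$, where $s$ is a stable letter and $u$ is a word in the base group that represents an element of the relevant associated subgroup.

\subsection{Dehn functions}\label{sec:dehn}

Fix a finite presentation $\langle S\mid R\rangle$. The \emph{area} $\Area(w)$ of a word $w$ is the least number of conjugates of elements of $R^{\pm1}$ whose product is freely equal to $w$. We call $w$ \emph{null-homotopic} if its area is finite. We say that $u$ \emph{can be rewritten as $v$ at cost $N$} if $\Area(uv^{-1})\le N$. Rewritings can be reversed and applied to subwords, and their costs add up under composition.

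The \emph{norm} $\|c\|$ of an integral cellular chain is the sum of the absolute values of its coefficients. A null-homotopic word $w$ defines a $1$-cycle in the Cayley $2$-complex, and $\HArea(w)$ is the least norm of a $2$-chain bounded by this cycle. We have $\HArea\le\Area$. Both quantities are invariant under free equality, conjugation, and inversion, and both are subadditive under products.

The functions $\delta(n)$ and $\FA(n)$ are the maxima of $\Area(w)$ and $\HArea(w)$, respectively, over null-homotopic words of length at most $n$. The function $\FV(n)$ is the least $N$ such that every $1$-cycle of norm at most $n$ bounds a $2$-chain of norm at most $N$.

We write $f\preccurlyeq g$ if there are positive integers $C_1,C_2,C$ with $f(n)\le Cg(C_1n+C_2)+Cn+C$ for all $n$, and $f\asymp g$ if $f\preccurlyeq g\preccurlyeq f$. Up to $\asymp$, the three functions above depend only on the group.

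\subsection{Plateaus and superadditivity}

\begin{lemma}\label{lem:plateau}
Let $\omega$ be positive and non-decreasing, and let $\nu\colon\N\to\N$ satisfy $\nu(m)\ge m$ and $\omega(\nu(m))/m\to\infty$. If $f$ has $\Phi$-plateaus for $\Phi(m)=m\,\nu(m)$, then $\overline f(n)\not\preccurlyeq nf(n)/\omega(n)$.
\end{lemma}

\begin{proof}
Let $m$ tend to infinity through the values in the definition of plateaus, and put $n=\nu(m)$. Then
\[
\overline f(n)\ge\lfloor n/m\rfloor f(m)\ge \frac{nf(m)}{2m}.
\]
Fix $C_1,C_2,C$ and let $n'=C_1n+C_2$. For large $m$ we have $n\le n'\le\Phi(m)$, and so
\[
C\,\frac{n'f(n')}{\omega(n')}+Cn+C\le \frac{3Cn'f(m)}{\omega(n)}+Cn+C.
\]
The right-hand side is $o(nf(m)/m)$, because $m/\omega(n)\to0$ and $f(m)\ge\Phi(m)\ge m^2$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:conj}, \ref{cor:free}, and \ref{cor:cycles}, assuming Theorem \ref{thm:main}]
If $f\preccurlyeq g$ with $g$ superadditive, then summing the defining inequality over the parts of a partition gives $\overline f\preccurlyeq g$. Hence, a function $f$ that is equivalent to a superadditive one satisfies $\overline f\preccurlyeq f$. Lemma~\ref{lem:plateau}, with $\omega(n)=n$ and $\nu(m)=m^2$, rules this out if $f$ has $m^3$-plateaus. This proves Corollary~\ref{cor:conj}.

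For Corollary~\ref{cor:free}, combine \eqref{eq:GS} with Lemma~\ref{lem:plateau}. In the first statement, take a computable $\nu$ with $\nu(m)\geq m$ and $\omega(\nu(m))\ge m^2$. In the second, take $\omega(n)=n^\varepsilon$ and $\nu(m)=m^{p-1}$, where $(p-1)\varepsilon>1$.

Finally, every infinite group satisfies $\FV\ge\overline{\FA}$. Indeed, given loops with homological areas $N_1,\dots,N_r$, translate them so far apart that no connected union of $N_1+\dots+N_r$ closed $2$-cells meets two of them. A filling of their sum with norm at most $N_1+\dots+N_r$ then contains disjoint fillings of the individual loops, so its norm cannot be smaller. Since $\overline{\FA}\not\preccurlyeq\FA$ when $\FA$ has $m^3$-plateaus, Corollary~\ref{cor:cycles} follows.
\end{proof}

\subsection{Embeddings into finitely presented groups}

We use the following case of \cite[Theorem 1.1]{BORS}.

\begin{theorem}[Birget--Ol'shanskii--Rips--Sapir]\label{thm:BORS}
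Let $c\geq1$ be an integer, and let $E$ be a finitely generated group whose word problem is solvable in time $O(n^c)$. Then $E$ is an undistorted subgroup of a finitely presented group with Dehn function $O(n^{8c+2})$.
\end{theorem}

To control torsion, we pass to a double of a free group, as in Higman's argument.

\begin{lemma}\label{lem:double}
For every $c$ there is $d$ with the following property. Let $E=F(T)/N$, with $T$ finite, have word problem solvable in time $O(n^c)$. Let $T'$ be a copy of $T$, and let $D=F(T)*_NF(T')$ be the double of $F(T)$ along $N$. Then $D$ embeds in a torsion-free finitely presented group $K$ such that $\delta_K(n)=O(n^d)$, and every element of $D$ of length $n$ in $K$ has length $O(n^2)$ with respect to $T\cup T'$.
\end{lemma}

\begin{proof}
Let $K_0=\langle S_0\mid R_0\rangle$ be given by Theorem~\ref{thm:BORS}, with $T\subseteq S_0$, and set $d_0=8c+2$ and $F_0=F(S_0)$. Consider the fibre product
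\[
L=\{(u,v)\in F_0\times F_0: u=v\text{ in }K_0\}.
\]
Let $(u,v)\in L$ have length at most $n$. By van Kampen's Lemma, $uv^{-1}$ is a product of $O(n^{d_0})$ conjugates of elements of $R_0^{\pm1}$, with conjugators of length $O(n^{d_0})$. Therefore, $(u,v)=(uv^{-1},1)(v,v)$ is a word of length $O(n^{2d_0})$ in the elements $(s,s)$ and $(r,1)$, where $s\in S_0$ and $r\in R_0$. In particular, $L$ is finitely generated, and the HNN extension
\[
K=\langle F_0\times F_0,\tau\mid [\tau,L]=1\rangle
\]
is finitely presented and torsion-free. As $F_0\times F_0$ has at most quadratic Dehn function, a pinch $\tau^{\mp1}g\tau^{\pm1}$ with $|g|\le n$ can be rewritten as $g$ at cost $O(n^{4d_0})$. This shortens the word, so $\delta_K(n)=O(n^{4d_0+1})$.

Identify $F(T)$ with $F(T)\times1$, so that $F(T)\cap L=N$. Map $D$ to $K$ by sending $f\in F(T)$ to $f$, and its copy $f'\in F(T')$ to $\tau^{-1}f\tau$. The image of an element of $D$ can be written as
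\[
g=f_0\tau^{-1}f_1\tau f_2\cdots\tau^{-1}f_{2m-1}\tau f_{2m},\qquad f_r\in F(T),\quad f_1,\dots,f_{2m-1}\notin N,
\]
with $m=0$ only for elements of $F(T)$. This expression has no pinches, so the map is injective.

Suppose that $g$ has length $n$ in $K$. A geodesic word for $g$ has no pinches either, so it has the form $g_0\tau^{-1}g_1\tau\cdots\tau g_{2m}$ with $g_r\in F_0\times F_0$. Since $\tau$ centralises $L$, Britton's Lemma gives inductively
\[
(f_0\cdots f_r)^{-1}(g_0\cdots g_r)\in L\qquad\text{for } r<2m.
\]
Thus, $f_0\cdots f_r$ has length at most $n$ in $K_0$. As $E$ is undistorted, there is $p_r\in F(T)$ of length $O(n)$ with $p_rN=f_0\cdots f_rN$. Killing $\tau$ shows that $p_{2m}=f_0\cdots f_{2m}$ equals $g_0\cdots g_{2m}$, so it has length at most $n$ in $F(T)$. For $f\in F(T)$, the conjugate $f\tau f^{-1}$ depends only on $fN$. Hence
\[
g=p_0\,\tau^{-1}(p_0^{-1}p_1)\tau\,(p_1^{-1}p_2)\cdots\tau\,(p_{2m-1}^{-1}p_{2m}),
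\]
which is a word of length $O(n^2)$ in $T\cup T'$.
\end{proof}

\section{Coloured words and the construction of the groups}\label{sec:construction}

We treat the two parts of Theorem~\ref{thm:main} together. Fix an abelian group $V$, an element $v_0\in V$, and a free group $Q=F(W)$ acting on $V$, in one of the following ways.
\begin{description}
\item[Case I] $V=\Z/2$, the element $v_0$ is its generator, and $Q$ is trivial.
\item[Case II] $V=\Z^2$, $v_0=(1,0)$, and $W=\{q_1,q_2\}$, where $q_1(\alpha,\beta)=(\alpha+\beta,\beta)$ and $q_2(\alpha,\beta)=(\alpha,\alpha+\beta)$.
\end{description}
In both cases, every element of $V$ is a sum of at most two elements of the orbit $Qv_0$. In Case II, this is the identity
\begin{equation}\label{eq:two}
(\alpha,\beta)=(\alpha-1,1)+(1,\beta-1)=q_1^{\alpha-2}q_2v_0+q_2^{\beta-1}v_0.
\end{equation}

\subsection{Central words}

Let $V[t^{\pm1}]$ be the $\Z[t^{\pm1}]$-module of Laurent polynomials with coefficients in $V$. Let $A$ be the group of matrices
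\[
\begin{pmatrix}1&f&h\\0&t^m&g\\0&0&1\end{pmatrix},\qquad m\in\Z,\quad f\in\Z[t^{\pm1}],\quad g,h\in V[t^{\pm1}].
\]
The matrices with $m=0$ and $f=g=0$ form a central subgroup $Z$, which we identify with $V[t^{\pm1}]$. The group $Q$ acts on $A$ by automorphisms through the entries $g$ and $h$.

The group $A$ has a finite generating set $X$ consisting of the diagonal matrix $a$ with $m=1$, the elementary matrix $x$ with $f=1$, and the elementary matrices $y_v$ with $g=v$, where $v$ ranges over the standard generators of $V$. We call a word in $X$ \emph{central} if it represents an element of $Z$. For $k\ge1$, the word
\[
\zeta_k=[x,\,a^ky_{v_0}a^{-k}]
\]
is central, has length $4k+4$, and represents $v_0t^k$.

\begin{lemma}\label{lem:entries}
In the matrix represented by a word of length $n\geq1$ in $X$, all exponents of $t$ lie in $[-n,n]$, and all coefficients are sums of at most $n^2$ standard generators of $\Z$ or $V$ and their inverses.
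\end{lemma}

\begin{proof}
Expand the product of the $n$ matrices. Each letter $x^{\pm1}$ contributes one monomial to $f$, each letter $y_v^{\pm1}$ contributes one to $g$, and each pair of such letters contributes at most one to $h$. The exponent of each monomial is the exponent sum of $a$ in a subword.
\end{proof}

\subsection{Coloured words}

Consider the central product
\[
B=(A\times A\times A)/\{(h_1,h_2,h_3)\in Z^3:h_1+h_2+h_3=0\}.
\]
It is generated by three commuting copies $A_1,A_2,A_3$ of $A$, which share the subgroup $Z$, and $B/Z\cong(A/Z)^3$. The group $Q$ acts diagonally on $B$. Let $X_i$ be the copy of $X$ that generates $A_i$.

\begin{definition}[Coloured words]
A \emph{coloured word} is a word in $X_1\cup X_2\cup X_3$, and the letters of $X_i$ have \emph{colour} $i$. For a word $w$ in $X$, we denote its copy in $X_i$ by $[w]_i$ and call it \emph{monochromatic}. A \emph{coloured bigon} is a word $[w]_i[w]_{i'}^{-1}$ in which $w$ is central.
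\end{definition}

Coloured bigons are trivial in $B$. We now select the central words that will be expensive to fill.

\begin{definition}[Admissible sequence]
A sequence of positive integers $k_1<\ell_1<k_2<\ell_2<\cdots$ is \emph{admissible} if the list of all pairs $(k_j,\ell_j)$ with $\ell_j\le n$ can be computed from $n$ in time $O(n^3)$.
\end{definition}

Fix an admissible sequence. Constants implicit in $O(\cdot)$, and the meaning of ``large $n$'', may depend on the sequence. A constant is \emph{absolute} if it does not.

Define $Q$-invariant subgroups of $Z$ by
\[
U_1=\bigoplus_j V(t^{k_j}-t^{\ell_j}),\qquad U_2=\bigoplus_jVt^{\ell_j},\qquad U=U_1+U_2=U_2\oplus\bigoplus_jVt^{k_j},
\]
and set
\[
E_1=A_2A_3/U_1,\qquad E_2=A_1A_3/U_2,\qquad M=B/U.
\]
Let $\overline A_i$ be the image of $A_i$ in $M$. For $i\in\{1,2\}$, the group $E_i$ is generated by $X_{3-i}\cup X_3$. It does not involve the colour $i$, so its natural image in $M$ commutes with $\overline A_i$. The word
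\[
z_j=[\zeta_{k_j}]_3
\]
is trivial in $M$, although it is trivial in neither $E_1$ nor $E_2$.

\begin{lemma}\label{lem:wp}
There is an absolute constant $c$ such that the word problems of $E_1$ and $E_2$ are solvable in time $O(n^c)$.
\end{lemma}

\begin{proof}
Given a word of length $n$, separate its two colours and compute the two matrices. By Lemma~\ref{lem:entries}, this takes polynomial time, and it does not involve the sequence. The word is trivial in $E_i$ exactly when both matrices lie in $Z$ and their sum lies in $U_i$. As no exponent exceeds $n$, the last condition can be read off from the pairs $(k_j,\ell_j)$ with $\ell_j\le n$.
\end{proof}

\subsection{Counterweights}

For $i\in\{1,2\}$, let $T_i$ be a new copy of the generating set $X_{3-i}\cup X_3$ of $E_i$. Let $D_i\le K_i$ be the groups obtained by applying Lemma~\ref{lem:double} to $E_i$, and put $S_i=T_i\cup T_i'$. Choose a finite presentation $\langle S\mid R\rangle$ of $K=K_1\times K_2$ such that $S$ contains $S_1$ and $S_2$. By Lemmas~\ref{lem:double} and~\ref{lem:wp}, the group $K$ is torsion-free and has the following properties.
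\begin{enumerate}[label=(K\arabic*)]
\item\label{K:dehn} There is an absolute constant $d_1\ge2$ such that $\delta_K(n)=O(n^{d_1})$.
\item\label{K:dist} An element of $D_i$ of length $n$ with respect to $S$ has length $O(n^2)$ with respect to $S_i$.
\end{enumerate}

For $\sigma\in T_i$, let $\varphi_i(\sigma)$ be the corresponding letter of $X_{3-i}\cup X_3$. For $\sigma\in T_i'$, let $\varphi_i(\sigma)$ be the empty word. We call $\varphi_i(\sigma)$ the \emph{counterweight} of $\sigma$, and extend $\varphi_i$ to words in $S_i$ letter by letter. The two factors of $D_i$ are amalgamated along the kernel of $F(T_i)\to E_i$, so $\varphi_i$ induces homomorphisms
\begin{equation}\label{eq:phi}
D_i\longrightarrow E_i\longrightarrow M.
\end{equation}

Let $P=K\times(M\rtimes Q)$. Since $\varphi_i(D_i)$ commutes with $\overline A_i$, the map $(g,b)\mapsto(g,\varphi_i(g)b)$ is an injective homomorphism $D_i\times\overline A_i\to P$. We define $G$ to be the multiple HNN extension
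\[
G=\bigl\langle P,s_1,s_2\bigm| s_i^{-1}(g,b)s_i=(g,\varphi_i(g)b)\ \text{ for } i\in\{1,2\},\ g\in D_i,\ b\in\overline A_i\bigr\rangle.
\]
In Case II, the groups $Z/U$ and $A/Z$ are torsion-free, and therefore so are $M$, $P$, and $G$.

Put $Y=X_1\cup X_2\cup X_3\cup W$. Let $\calG$ be the finite presentation with generators $S\cup Y\cup\{s_1,s_2\}$ and the following relations.
\begin{enumerate}[label=(R\arabic*)]
\item\label{R:K} The relations $R$ of $K$.
\item\label{R:comm} Every letter of $S$ commutes with every letter of $Y$.
\item\label{R:col} Letters of different colours commute.
\item\label{R:Q} For $q\in W^{\pm1}$, $i\in\{1,2,3\}$, and $b\in X_i$, a relation expressing $qbq^{-1}$ as a word of length at most two in $X_i$, according to the action of $Q$.
\item\label{R:weight} $s_i^{-1}\sigma s_i=\sigma\varphi_i(\sigma)$ for $i\in\{1,2\}$ and $\sigma\in S_i$.
\item\label{R:own} $s_i^{-1}bs_i=b$ for $i\in\{1,2\}$ and $b\in X_i$.
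\end{enumerate}
All of these hold in $G$. From now on, areas are taken with respect to $\calG$.

\subsection{Reduction to area estimates}

For $d\ge1$, let $\Omega_d(n)=n^d$ in Case I. In Case II, let $\Omega_d$ be the $d$-fold iterate of $n\mapsto2^n$.

\begin{theorem}\label{thm:estimates}
The presentation $\calG$ defines the group $G$, and there is an absolute constant $d$ such that the following hold.
\begin{enumerate}
\item\label{est:z} $\Area(z_j)=O(\ell_j^{\,d})$.
\item\label{est:upper} For large $n$, every null-homotopic word of length at most $n$ can be rewritten, at cost $\Omega_d(n)$, as a product of conjugates of the words $z_j$ with $k_j\le\Omega_d(n)$, in which each $z_j$ is used at most twice.
\item\label{est:lower} $\HArea(z_j)\ge\ell_j$.
\end{enumerate}
\end{theorem}

Since $d$ is absolute, we are free to choose the sequence after $d$ is known.

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Theorem \ref{thm:estimates}]
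We may assume $\Phi(m)\ge m$. Write $m_j=4k_j+4=|z_j|$ and $n_j=\Phi(m_j)$. We choose an admissible sequence with
\begin{equation}\label{eq:choice}
k_1=1,\qquad \ell_j\ge\Omega_{d+2}(n_j),\qquad k_{j+1}=\ell_j+1.
\end{equation}
For part \eqref{main:poly}, we work in Case I and set $\ell_j=m_j^{p(d+2)}$. This sequence is admissible by binary arithmetic. For part \eqref{main:tf}, we work in Case II. Fix a Turing machine that, on input $k$, writes $\Omega_{d+2}(\Phi(4k+4))$ in unary, and let $\ell_j$ be its running time on input $k_j$. The pairs with $\ell_j\le n$ are found by at most $n$ runs of at most $n$ steps each, so this sequence is admissible too.

Let $(\mathcal A,f)$ be either $(\Area,\delta)$ or $(\HArea,\FA)$. We have $j\le n_j$, and $\ell_r<n_j$ for $r<j$. Thus, Theorem~\ref{thm:estimates}\,\eqref{est:z} gives $\sum_{r<j}\mathcal A(z_r)=O(n_j^{d+1})$. Moreover, $k_{j+1}>\Omega_d(n_j)$. For large $j$, Theorem~\ref{thm:estimates}\,\eqref{est:upper} and \eqref{eq:choice} therefore yield
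\[
f(n_j)\le\Omega_d(n_j)+O(n_j^{d+1})+2\mathcal A(z_j)\le\ell_j+2\mathcal A(z_j).
\]
By Theorem~\ref{thm:estimates}\,\eqref{est:lower}, we have $n_j\le\ell_j\le\mathcal A(z_j)\le f(m_j)$. Hence $f(m_j)\geq\Phi(m_j)$ and $f(\Phi(m_j))\le3f(m_j)$, so $f$ has $\Phi$-plateaus.

The same estimates show that, for large $n$,
\[
\delta(n)\le\Omega_d(n)+\sum_{k_j\le\Omega_d(n)}O(\ell_j^{\,d}).
\]
In part \eqref{main:poly}, this bound is polynomial, because $\ell_j$ is a fixed polynomial in $k_j$. In part \eqref{main:tf}, it is computable, so the torsion-free group $G$ has solvable word problem.
\end{proof}

\section{Upper bounds}\label{sec:upper}

In this section, we show that $\calG$ presents $G$ and prove parts \eqref{est:z} and \eqref{est:upper} of Theorem~\ref{thm:estimates}.

We call a quantity depending on $n$ \emph{moderate} if there is an absolute constant $d$ such that it is at most $\Omega_d(n)$ for large $n$. Moderate bounds are closed under sums, products, and composition, and under multiplication by constants that depend on the sequence.

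\subsection{Fundamental pieces}

The counterweights carry fillings from $K$ over to coloured words. For a word $e$ in $S_i$, the relations \ref{R:weight} attach a counterweight to every letter, and the relations \ref{R:comm} collect the counterweights on the right. Thus,
\begin{equation}\label{eq:cross}
s_i^{-1}es_i\ \text{ can be rewritten as }\ e\,\varphi_i(e)\ \text{ at cost }O(|e|^2).
\end{equation}

\begin{lemma}\label{lem:transfer}
Let $i\in\{1,2\}$, and let $u$ be a word in $X_{3-i}\cup X_3$ that is trivial in $E_i$. Then $\Area(u)=O(|u|^{d_1})$.
\end{lemma}

\begin{proof}
Let $e$ be the copy of $u$ in $T_i$, followed by the inverse of the copy of $u$ in $T_i'$. Then $e$ is trivial in $D_i\le K$, and $\varphi_i(e)=u$. By \eqref{eq:cross}, we have $\Area(u)\le2\Area(e)+O(|u|^2)$. Now apply \ref{K:dehn}.
\end{proof}

\begin{corollary}\label{cor:pieces}\leavevmode
\begin{enumerate}
\item\label{piece:bigon} A coloured bigon of length $n$ has area $O(n^{d_1})$.
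\item\label{piece:mono} If a word $w$ in $X$ represents an element of $U_1$ or of $U_2$, then $\Area([w]_3)=O(|w|^{d_1})$.
\item\label{piece:z} $\Area(z_j)=O(\ell_j^{\,d_1})$.
\end{enumerate}
\end{corollary}

\begin{proof}
A bigon with colours $2$ and $3$ is trivial in $E_1$, and one with colours $1$ and $3$ is trivial in $E_2$. A bigon with colours $1$ and $2$ is freely equal to a product of two such bigons. So \eqref{piece:bigon} follows from Lemma~\ref{lem:transfer}, and so does \eqref{piece:mono}. For \eqref{piece:z}, apply \eqref{piece:mono} to $\zeta_{k_j}\zeta_{\ell_j}^{-1}$ and to $\zeta_{\ell_j}$, which represent elements of $U_1$ and $U_2$, respectively.
\end{proof}

The next lemma is the point of the construction. Its hypothesis concerns the quotient $M$, in which the words $z_j$ are trivial, but the rewriting never has to fill these words.

\begin{lemma}[Recolouring]\label{lem:recolour}
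Let $i\in\{1,2,3\}$, and let $\mu$ be a word in $Y$ of length at most $n$ that represents an element of $\overline A_i$ in $M\rtimes Q$. Then $\mu$ can be rewritten, at moderate cost, as a monochromatic word $[w]_i$ of moderate length that equals $\mu$ in $B\rtimes Q$.
\end{lemma}

\begin{proof}
In Case II, we first use \ref{R:Q} to move the letters of $W^{\pm1}$ to the right end, starting from the rightmost one. Each of them at most doubles the number of coloured letters, so the cost and the resulting length are moderate. The word in $W$ that accumulates is freely trivial, and we delete it. In Case I, this step is not needed.

Next, we use \ref{R:col} to sort the colours at quadratic cost, obtaining a word $[w_1]_1[w_2]_2[w_3]_3$. Projecting to $B/Z\cong(A/Z)^3$, which is a quotient of $M$, shows that $w_{i'}$ is central for both $i'\ne i$. Two applications of Corollary~\ref{cor:pieces}\,\eqref{piece:bigon} therefore rewrite the word as $[w_1w_2w_3]_i$. None of these steps changes the element of $B\rtimes Q$ that the word represents.
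\end{proof}

\subsection{Putting the pieces together}

We first remove the stable letters, one corridor at a time.

\begin{lemma}\label{lem:britton}
A word of length at most $n$ that is trivial in $G$ can be rewritten, at moderate cost, as a word in $Y$ of length $O(n^3)$ that is trivial in $M\rtimes Q$.
\end{lemma}

\begin{proof}
We remove pinches in such a way that each step preserves the number of letters from $S^{\pm1}$ and adds $O(n^2)$ letters from $Y^{\pm1}$. There are at most $n/2$ steps, so the word has length $O(n^3)$ after each of them.

If a stable letter is still present, then Britton's Lemma provides a pinch $s_i^{\mp1}us_i^{\pm1}$. Using \ref{R:comm}, rewrite $u$ as $\kappa\mu$, where $\kappa$ is a word in $S$ with $|\kappa|\le n$ and $\mu$ is a word in $Y$. The word $\kappa$ represents an element of $D_i$. By \ref{K:dist} and \ref{K:dehn}, it can be rewritten at moderate cost as a word $e$ in $S_i$ of length $O(n^2)$.

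Suppose that the pinch is $s_i^{-1}us_i$. Then $\mu$ represents an element of $\overline A_i$. By Lemma~\ref{lem:recolour}, we may rewrite $\mu$ in the colour $i$, move $s_i$ past it using \ref{R:own}, and restore $\mu$. Thus, $s_i$ commutes with $\mu$ at moderate cost. Together with \eqref{eq:cross}, this gives rewritings
\[
s_i^{-1}\kappa\mu s_i\ \to\ s_i^{-1}es_i\,\mu\ \to\ e\,\varphi_i(e)\mu\ \to\ \kappa\,\varphi_i(e)\mu.
\]

Suppose instead that the pinch is $s_ius_i^{-1}$. Then $\mu'=\varphi_i(e)^{-1}\mu$ represents an element of $\overline A_i$, so it commutes with $s_i$ at moderate cost. We rewrite
\[
s_i\kappa\mu s_i^{-1}\ \to\ s_i\,e\,\varphi_i(e)\,\mu's_i^{-1}\ \to\ s_i\,e\,\varphi_i(e)\,s_i^{-1}\mu'\ \to\ e\mu'\ \to\ \kappa\,\varphi_i(e)^{-1}\mu.
\]

In both cases, the cost is moderate and the numbers of letters change as claimed. When no stable letters remain, the word is trivial in $P$. We separate it as $\kappa\mu$ once more and fill $\kappa$ using \ref{K:dehn}.
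\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:estimates}, except for part \eqref{est:lower}]
Take a word of length at most $n$ that is trivial in $G$, and let $\mu$ be the word given by Lemma~\ref{lem:britton}. In $B\rtimes Q$, it represents an element
\[
h=\sum_j v_jt^{k_j}+h'\in U,\qquad v_j\in V,\quad h'\in U_2.
\]
By Lemmas~\ref{lem:recolour} and~\ref{lem:entries}, the exponents and coefficients of $h$ have moderate size.

Write each nonzero $v_j$ as a sum of at most two elements $qv_0$ with $q\in Q$. By \eqref{eq:two}, the words $q$ can be chosen of moderate length. Let $\xi$ be the product of all the corresponding conjugates $qz_jq^{-1}$. Then $\xi$ has moderate length, and $\mu\xi^{-1}$ represents $h'\in U_2$ in $B\rtimes Q$. By Lemma~\ref{lem:recolour} with $i=3$ and Corollary~\ref{cor:pieces}\,\eqref{piece:mono}, the word $\mu\xi^{-1}$ has moderate area. So the original word can be rewritten as $\xi$ at moderate cost.

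By Corollary~\ref{cor:pieces}\,\eqref{piece:z}, the word $\xi$ has finite area. Hence every word that is trivial in $G$ has finite area, and $\calG$ presents $G$. Taking $d\ge d_1$ to be a sufficiently large absolute constant gives parts \eqref{est:z} and \eqref{est:upper}.
\end{proof}

\section{Lower bounds}\label{sec:lower}

It remains to prove that $\HArea(z_j)\ge\ell_j$. The word $z_j$ contains no stable letters, so in any filling the cells that involve $s_1$ or $s_2$ close up into annuli. We define an invariant of cycles that detects $z_j$, and show that it takes the same value on the two sides of a short annulus.

\subsection{An invariant of cycles}

Fix $j$, and let $\lambda\colon U\to V$ be the coefficient of $t^{k_j}$. Let $\pi\colon G\to Q$ be the homomorphism that fixes $W$ and kills all other generators. Put $\widetilde P=K\times(B\rtimes Q)$, so that $P=\widetilde P/U$. Conjugation by a word $p$ in $S\cup Y$ acts on $U\le\widetilde P$ as $\pi(p)$.

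Let $\Gamma$ be the Cayley graph of $\calG$ with the edges labelled $s_1$ and $s_2$ removed. We write $(g,u)$ for the path that starts at $g\in G$ and has label $u$, and also for the corresponding $1$-chain. If $(g,u)$ is a closed path in $\Gamma$, then $u$ is trivial in $P$, so it represents an element $\tilde u\in U$ in $\widetilde P$.

\begin{lemma}\label{lem:chi}
There is a homomorphism $\chi$ from the group of integral $1$-cycles of $\Gamma$ to $V$ such that
\[
\chi(g,u)=\pi(g)\,\lambda(\tilde u)
\]
for every closed path $(g,u)$ in $\Gamma$. It vanishes on the boundaries of the $2$-cells of types \ref{R:K}--\ref{R:Q}, and $\chi(1,z_j)=v_0$.
\end{lemma}

\begin{proof}
For fixed $g$, the formula defines a homomorphism $\pi_1(\Gamma,g)\to V$. Moving the base point along a path labelled $p$ replaces $(g,u)$ by $(gp,p^{-1}up)$. Since $\lambda$ is $Q$-equivariant, this does not change the value. The formula therefore defines a homomorphism on $H_1(\Gamma;\Z)$, which is the group of $1$-cycles. The relations \ref{R:K}--\ref{R:Q} hold in $\widetilde P$, and $\tilde z_j=v_0t^{k_j}$, which gives the last two claims.
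\end{proof}

\subsection{Annuli}

Let $i\in\{1,2\}$. For a word $u$ in $S_i\cup X_i$, let $\hat u$ be the word obtained by substituting $\sigma\varphi_i(\sigma)$ for each $\sigma\in S_i$ and keeping the letters of $X_i$. If $(g,u)$ is closed, then so is $(gs_i,\hat u)$. These two paths are the sides of an $s_i$-annulus with $|u|$ cells.

\begin{lemma}\label{lem:annulus}
Let $(g,u)$ be a closed path whose label is a word in $S_i\cup X_i$ with $|u|<\ell_j$. Then $\chi(g,u)=\chi(gs_i,\hat u)$.
\end{lemma}

\begin{proof}
Let $e$ be obtained from $u$ by deleting the letters of $X_i^{\pm1}$. Since $u$ is trivial in $P$, the word $e$ is trivial in $K$, and hence in $D_i$. By \eqref{eq:phi}, the word $\varphi_i(e)$ is trivial in $E_i$, so it represents some $h\in U_i$ in $B$. The counterweights commute with $K$ and with $A_i$, so the elements of $U$ represented by $\hat u$ and $u$ differ by $h$. As $\pi(gs_i)=\pi(g)$, it suffices to show that $\lambda(h)=0$.

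If $i=2$, this holds because $\lambda$ vanishes on $U_2$. If $i=1$, then $\lambda(h)$ is the negative of the coefficient of $t^{\ell_j}$ in $h$. That coefficient is zero by Lemma~\ref{lem:entries}, applied to each of the two colours of $\varphi_1(e)$, because $|\varphi_1(e)|<\ell_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:estimates}\,\eqref{est:lower}]
Suppose that $c$ is an integral $2$-chain with $\partial c=(1,z_j)$ and $\|c\|<\ell_j$. Write $c=c_0+c_1+c_2$, where $c_0$ is supported on cells of types \ref{R:K}--\ref{R:Q} and, for $i\in\{1,2\}$, the chain $c_i$ is supported on cells that involve $s_i$. By Lemma~\ref{lem:chi}, we have $\chi(\partial c_0)=0$.

The cells that involve $s_i$ correspond bijectively to the edges $(g,\sigma)$ with $\sigma\in S_i\cup X_i$. Suitably oriented, the cell corresponding to $(g,\sigma)$ has boundary
\[
(g,\sigma)-(gs_i,\hat\sigma)+(g\sigma,s_i)-(g,s_i).
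\]
Let $b_i$ be the $1$-chain that corresponds to $c_i$ under this bijection. No edge labelled $s_i$ occurs in $\partial c$ or in the boundary of any other cell. So these edges cancel in $\partial c_i$, which says exactly that $b_i$ is a cycle.

Therefore, $b_i$ is a sum of closed paths $(g_r,u_r)$, labelled by words in $S_i\cup X_i$, of total length $\|b_i\|=\|c_i\|<\ell_j$. We obtain
\[
\partial c_i=\sum_r\bigl((g_r,u_r)-(g_rs_i,\hat u_r)\bigr),
\]
and Lemma~\ref{lem:annulus} gives $\chi(\partial c_i)=0$. Hence $v_0=\chi(1,z_j)=\chi(\partial c)=0$, a contradiction.
\end{proof}

\end{document}
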